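\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\rX}{\mathsf X}
\newcommand{\rY}{\mathsf Y}
\newcommand{\rZ}{\mathsf Z}
\newcommand{\ind}{\mathbf 1}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\cemb}{\overset{c}{\hookrightarrow}}
\allowdisplaybreaks[1]

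\begin{document}
\title[{Classifying complemented subspaces of $L_1[0,1]$}]{On the complexity of classifying the complemented subspaces of $L_1[0,1]$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that isomorphism between complemented subspaces of $L_1[0,1]$ is a complete analytic equivalence relation. Classifying these subspaces is therefore exactly as hard as classifying all separable Banach spaces. More precisely, their complemented embeddings realise every analytic quasi-order, and every $\sigma$-compact quasi-order on the Cantor set is realised by subspaces with the Schur property. We also prove the Bourgain--Rosenthal--Schechtman theorem for $p=1$.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

The programme of listing the complemented subspaces of the classical Banach spaces goes back to Pe\l czy\'nski~\cite{Pel}, who showed that $c_0$ and $\ell_p$, $1\le p<\infty$, each have a single infinite-dimensional one up to isomorphism. For $L_p[0,1]$ with $1<p<\infty$ and $p\ne2$, no countable list exists. Bourgain, Rosenthal and Schechtman~\cite{BRS} used well-founded trees to build complemented subspaces which contain no copy of $L_p[0,1]$, although every separable space containing all of them does. Their argument does not reach $p=1$; see~\cite{KMS} for the failure of complementation of these subspaces in spaces close to $L_1$. Bourgain~\cite{Bourgain} obtained an analogue for $\mathcal L_1$-spaces, without complementation in $L_1[0,1]$.

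For $L_1[0,1]$ the expected list had two entries. Lindenstrauss and Rosenthal~\cite{LinRos} asked whether $\ell_1$ and $L_1[0,1]$ exhaust its infinite-dimensional complemented subspaces. Such a subspace is isomorphic to $\ell_1$ when it has the Radon--Nikod\'ym property, by Lewis and Stegall~\cite{LS}, and to $L_1[0,1]$ when it contains a copy of that space, by Enflo and Starbird~\cite{ES}. Acuaviva~\cite{Acuaviva} recently found two further spaces, one with the Schur property and one containing $\ell_2$, and announced that his method gives continuum many.

This leaves the classification problem itself, since a class with continuum many members may still have simple complete invariants. Borel reducibility provides the standard measure of the difficulty of such a problem. Ferenczi, Louveau and Rosendal~\cite{FLR} proved that isomorphism of separable Banach spaces is \emph{complete analytic}: every analytic equivalence relation reduces to it. Earlier, Ferenczi and Galego~\cite{FG} had obtained lower bounds for the class of all closed subspaces of $\ell_1$ or of $L_1[0,1]$. We show that the maximal complexity is already attained by the complemented subspaces of $L_1[0,1]$. We write $Y\cemb Z$ when $Y$ is isomorphic to a complemented subspace of $Z$.

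\begin{maintheorem}\label{thm:main}
There is a complemented subspace $\mathcal U$ of $L_1[0,1]$, containing no copy of $L_1[0,1]$, with the following property. For every analytic quasi-order $\preccurlyeq$ on $2^\N$ there is a strongly continuous family $(\Pi_a)_{a\in2^\N}$ of contractive projections on $\mathcal U$ whose ranges $\mathcal U_a$ satisfy
\begin{equation}\label{eq:main}
\mathcal U_a\cemb\mathcal U_b\iff a\preccurlyeq b,\qquad
\mathcal U_a\cong\mathcal U_b\iff a\preccurlyeq b\text{ and }b\preccurlyeq a.
\end{equation}
In particular, among the complemented subspaces of $L_1[0,1]$, isomorphism is a complete analytic equivalence relation and complemented embeddability is a complete analytic quasi-order.
\end{maintheorem}

Thus one can assign to each separable Banach space $Z$, in a Borel way, a projection $P_Z$ on $L_1[0,1]$ so that $Y\cong Z$ if and only if the ranges of $P_Y$ and $P_Z$ are isomorphic. Any Borel system of complete invariants for the complemented subspaces of $L_1[0,1]$ would classify all separable Banach spaces. A large part of this complexity persists under the Schur property.

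\begin{maintheorem}\label{thm:schur}
There is a complemented subspace $\mathcal V$ of $L_1[0,1]$ with the Schur property such that, for every $\sigma$-compact quasi-order $\preccurlyeq$ on $2^\N$, some Borel family of contractive projections on $\mathcal V$ has ranges satisfying~\eqref{eq:main}. In particular, isomorphism of complemented Schur subspaces of $L_1[0,1]$ is not Borel reducible to the orbit relation of any Borel action of a Polish group.
\end{maintheorem}

Taking equality for $\preccurlyeq$ gives a proof that there are continuum many isomorphism types, as announced in~\cite{Acuaviva}. A variant of the construction supplies the missing case of the theorem of Bourgain, Rosenthal and Schechtman.

\begin{maintheorem}\label{thm:brs}
If a separable Banach space contains a copy of every complemented subspace of $L_1[0,1]$ that is not isomorphic to $L_1[0,1]$, then it contains a copy of $L_1[0,1]$.
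\end{maintheorem}

All three theorems hold over both scalar fields, and all our examples are ranges of projections of norm at most $4+3\sqrt2$. We do not determine the exact complexity of the Schur class.

Two ingredients come from earlier work. The passage from a convolution semigroup to a projection is Acuaviva's~\cite[Section~3]{Acuaviva}, as is the use of compactness on $L_2$ to obtain the Schur property. The coding of quasi-orders by trees is that of Louveau and Rosendal~\cite{LouRos}, used as in~\cite{FLR}. In~\cite{FLR} the branches of a tree are recognised through copies of $\ell_p$, $1<p<2$. These spaces are never complemented in $L_1[0,1]$, and our contribution is a family of semigroups whose branches can be recognised by an information inequality. The method is related to the study of non-interactive simulation of joint distributions~\cite{KA} and to data-processing estimates by comparison with erasure channels~\cite{PW}. We prove the estimates that we need.

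Section~\ref{sec:construction} places a finite group at each node of a labelled tree. Two kinds of noise act on the product. Each coordinate performs a random walk on an expander determined by its label, and each node occasionally erases all coordinates at or above it. The erasure rates are summable along a branch, so an entire branch survives with positive probability. Proposition~\ref{prop:projection} turns this semigroup into a complemented subspace of an $L_1$-space.

The main step is Proposition~\ref{prop:branch}, proved in Section~\ref{sec:branches}. A complemented embedding lets the noise of one tree simulate the noise of a single branch on an event of positive probability. On that event almost no information can be lost. We show that the information must then be stored along a branch, in coordinates carrying the correct labels. Sections~\ref{sec:universal}, \ref{sec:schur} and~\ref{sec:wf} deduce the three theorems.

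\section{Preliminaries}

Here $\N$ denotes the positive integers, $\N_0=\N\cup\{0\}$, and logarithms are natural. The scalar field is $\mathbb R$ or $\mathbb C$. We write $\ell_1(Z)$ for the $\ell_1$-sum of countably many copies of $Z$. By Pe\l czy\'nski's decomposition method~\cite{Pel},
\begin{equation}\label{eq:decomposition}
\ell_1(Y)\cemb\ell_1(Z)\ \text{ and }\ \ell_1(Z)\cemb\ell_1(Y)\quad\Longrightarrow\quad \ell_1(Y)\cong\ell_1(Z).
\end{equation}

Our reference for descriptive set theory is~\cite{Kechris}. A \emph{quasi-order} is a reflexive transitive relation. A relation $R$ on a standard Borel space is \emph{Borel reducible} to a relation $R'$ if some Borel map $f$ satisfies $aRb\iff f(a)R'f(b)$. An analytic quasi-order, or equivalence relation, is \emph{complete} if every analytic relation of the same kind is Borel reducible to it. It suffices to reduce relations on $2^\N$: embed the underlying space as a Borel subset of $2^\N$ and extend the relation by equality.

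We code complemented subspaces of $L_1[0,1]$ by projections, with the Borel structure of the strong operator topology. Closed balls of operators are Polish in this topology, and composition is continuous on them. Hence the projections form a standard Borel space. The ranges of $P$ and $Q$ are isomorphic exactly when $P=BA$ and $Q=AB$ for some operators $A,B$. The first range embeds complementably in the second exactly when $P=BQA$ for some $A,B$. Both relations are therefore analytic.

We use the following normal form from~\cite{LouRos}; it is also stated in~\cite{FLR}. Initial segments are denoted by $a|n$, and sequences of equal length are added termwise.

\begin{theorem}[Louveau--Rosendal]\label{thm:normal}
Let $\preccurlyeq$ be an analytic quasi-order on $2^\N$. There is a set $\mathcal S\subset\bigcup_n 2^n\times2^n\times\N_0^n$, closed under initial segments, such that
\begin{enumerate}
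\item[(i)] $a\preccurlyeq b$ if and only if some $\alpha\in\N_0^\N$ has $(a|n,b|n,\alpha|n)\in\mathcal S$ for all $n$;
\item[(ii)] $(v,v,s)\in\mathcal S$ whenever $v$ and $s$ have the same length;
\item[(iii)] $(v,v',s)\in\mathcal S$ and $(v',v'',s')\in\mathcal S$ imply $(v,v'',s+s')\in\mathcal S$.
\end{enumerate}
\end{theorem}

All groups below are finite or countable products of copies of $\mathbb Z/2\mathbb Z$, written additively, and $m$ always denotes Haar probability measure. Their characters are real, and convolution by a probability measure is self-adjoint on $L_2$.

An operator $A$ between $L_1$-spaces has a \emph{modulus} $|A|$. This is a positive operator of the same norm with $|Af|\le|A|\,|f|$; see~\cite{CK}. A positive operator $A\colon L_1(G)\to L_1(G')$ determines a finite positive Borel measure $\Gamma_A$ on $G\times G'$ through
\begin{equation*}
\int f(x)g(y)\,d\Gamma_A(x,y)=\int (Af)g\,dm\qquad(f,g\text{ bounded and Borel}).
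\end{equation*}
Indeed, this formula defines an additive function on the clopen sets, which is countably additive by compactness; compare~\cite{Kalton}. The map $A\mapsto\Gamma_A$ is additive and increasing.

\section{The general construction}\label{sec:construction}

We first fix a sequence of expanders of rapidly increasing size. They are random Cayley graphs, as in~\cite{AR}.

\begin{lemma}\label{lem:groups}
There are groups $H_k=(\mathbb Z/2\mathbb Z)^{d_k}$, probability measures $\kappa_k$ on $H_k$ and sets $\Lambda_k\subset H_k$, for $k\in\N$, with the following properties, where $h_k=\log|H_k|$ and $h_0=1$.
\begin{enumerate}
\item[(i)] $h_k\ge8^kh_{k-1}$.
\item[(ii)] $|\widehat\kappa_k(\chi)|\le e^{-h_{k-1}}$ for every nontrivial character $\chi$ of $H_k$.
\item[(iii)] $|\Lambda_k|\le e^{\sqrt{h_k}}$, and $\kappa_k^{*j}(\Lambda_k)=1$ for $0\le j\le k^3$.
\end{enumerate}
\end{lemma}
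\begin{proof}
Suppose that $h_{k-1}$ is known, and put $\rho=e^{-h_{k-1}}$. For $d\in\N$, choose $s=\lceil4d\rho^{-2}\rceil$ independent uniform points of $(\mathbb Z/2\mathbb Z)^d$, and let $\kappa$ be their empirical measure. For each nontrivial $\chi$, Hoeffding's inequality bounds the probability that $|\widehat\kappa(\chi)|>\rho$ by $2e^{-s\rho^2/2}\le2e^{-2d}$. Since $2^{d+1}e^{-2d}<1$, some choice satisfies~(ii). Let $\Lambda$ consist of all sums of at most $k^3$ of the chosen points, repetitions being allowed. Then $\log|\Lambda|\le k^3\log(s+1)=O(\log d)$, so (i) and (iii) hold for large $d$.
\end{proof}

A \emph{tree} is a set $T$ of nonempty finite sequences over a countable alphabet, closed under nonempty initial segments. We write $|t|$ for the length of a node $t$, and $s\sqsubseteq t$ if $t$ extends or equals $s$. A \emph{subtree} is a subset which is itself a tree. A \emph{branch} is an infinite sequence of nodes $t_1\sqsubseteq t_2\sqsubseteq\cdots$ with $|t_n|=n$, and $T$ is \emph{well founded} if it has no branch. A \emph{labelled tree} carries a map $k\colon T\to\N$ with $k(t)\ge|t|$. Its group is
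\begin{equation*}
G_T=\prod_{t\in T}H_{k(t)}.
\end{equation*}
For $D\subset T$, let $E_D$ be conditional expectation onto the coordinates in $D$.

Fix a labelled tree $T$ and $\lambda\in\{0,1\}$. The value $\lambda=0$ switches off the random walks and will serve only for Theorem~\ref{thm:brs}. For $u\ge0$, let $\omega=(M_t,N_t)_{t\in T}$ consist of independent Poisson variables with means
\begin{equation}\label{eq:clocks}
\Ex M_t=u2^{-|t|},\qquad \Ex N_t=\lambda uk(t).
\end{equation}
Call $t$ \emph{erased} if $M_s\ge1$ for some node $s\sqsubseteq t$. Define probability measures on $G_T$ by
\begin{equation*}
\mu^\omega=\bigotimes_{t\in T}\mu_t^\omega,\qquad
\mu_t^\omega=\begin{cases}m,&t\text{ erased},\\ \kappa_{k(t)}^{*N_t},&\text{otherwise},\end{cases}
\qquad \mu_u=\Ex\,\mu^\omega.
\end{equation*}
Let $C_u$ be convolution by $\mu_u$ on $L_1(G_T)$.

\begin{lemma}\label{lem:semigroup}
The operators $C_u$ form a strongly continuous semigroup of positive contractions. Let $\chi=(\chi_t)_{t\in T}$ be a character, let $F$ be the finite set of nodes at which $\chi_t$ is nontrivial, and let $\overline F$ be the smallest subtree containing $F$. Then $C_u\chi=e^{-u\psi(\chi)}\chi$, where
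\begin{equation}\label{eq:symbol}
\psi(\chi)=\sum_{s\in\overline F}2^{-|s|}+\lambda\sum_{t\in F}k(t)\bigl(1-\widehat\kappa_{k(t)}(\chi_t)\bigr).
\end{equation}
\end{lemma}
\begin{proof}
The Fourier coefficient of $\mu^\omega$ at $\chi$ vanishes unless $M_s=0$ for all $s\in\overline F$. In that case it equals $\prod_{t\in F}\widehat\kappa_{k(t)}(\chi_t)^{N_t}$. Taking expectations gives~\eqref{eq:symbol}. The semigroup law and strong continuity thus hold on the span of the characters. They extend to $L_1(G_T)$ because this span is dense and each $\mu_u$ is a probability measure.
\end{proof}

Following~\cite{Acuaviva}, put $S_n=\int_0^\infty2^ne^{-2^nu}C_u\,du$ for $n\in\N_0$, the integral being taken in the strong sense. Then $S_n\chi=(1+2^{-n}\psi(\chi))^{-1}\chi$, and $S_n\to I$ strongly. Let $\X_T^\lambda$ be the space of those $f\in L_1(G_T)$ for which
\begin{equation*}
\norm{f}_{\X_T^\lambda}=\norm{f}_1+\sum_{n=1}^\infty2^{n/2}\norm{(I-S_n)f}_1<\infty.
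\end{equation*}
We abbreviate $\X_T^1$ to $\X_T$. The map $J$ given by $(Jf)_0=f$ and $(Jf)_n=2^{n/2}(I-S_n)f$ is an isometry of $\X_T^\lambda$ onto a closed subspace of $\E_T=\ell_1(\N_0;L_1(G_T))$. If $T$ is infinite, both $\E_T$ and $\ell_1(\E_T)$ are isometric to $L_1[0,1]$.

\begin{lemma}\label{lem:subtree}
For each subtree $T'\subset T$, the operator $E_{T'}$ is a contractive projection on $\X_T^\lambda$ whose range is isometric to $\X_{T'}^\lambda$. The map $T'\mapsto E_{T'}$ is continuous from the product topology of $2^T$ to the strong operator topology.
\end{lemma}
\begin{proof}
Each $E_D$ is contractive on $L_1(G_T)$ and commutes with convolutions, so it is contractive on $\X_T^\lambda$. For a character depending only on $T'$, formula~\eqref{eq:symbol} gives the same value in $T$ and in $T'$. This identifies the range. As finite sets $F$ increase to $T$, dominated convergence in the series defining the norm gives $E_Ff\to f$ in $\X_T^\lambda$. Finally, $E_{T'}E_Ff=E_{T'\cap F}f$ is a locally constant function of $T'$.
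\end{proof}

The next result is Acuaviva's projection theorem, whose proof applies to our semigroups. We include the argument because we also need the domination~\eqref{eq:domination}.

\begin{proposition}\label{prop:projection}
The formula $Kx=S_0x_0+\sum_{n\ge1}2^{-n/2}S_{n-1}x_n$ defines an operator $K\colon\E_T\to\X_T^\lambda$ with $KJ=I$ and $\norm{K}\le4+3\sqrt2$. Thus $P=JK$ projects $\E_T$ onto $J\X_T^\lambda$. There are positive measures $w_{ij}$ on $(0,\infty)$ such that the blocks of $P$ satisfy
\begin{equation}\label{eq:domination}
|P_{ij}f|\le\int_0^\infty C_u|f|\,dw_{ij}(u),\qquad \sup_j\sum_i\norm{w_{ij}}\le4+3\sqrt2.
\end{equation}
\end{proposition}
\begin{proof}
Evaluation on characters gives
\begin{equation*}
(I-S_i)S_j=2^{j-i}S_i(I-S_j),\qquad S_{n-1}(I-S_n)=S_n-S_{n-1}.
\end{equation*}
The series for $Kx$ converges in $L_1(G_T)$. Put $r=2^{-1/2}$. By the first identity, the $i$th coordinate of $JKx$ is $\sum_jP_{ij}x_j$, where $P_{00}=S_0$ and, for $i,j\ge1$,
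\begin{equation*}
P_{0j}=r^jS_{j-1},\qquad P_{i0}=r^iS_i(I-S_0),\qquad
P_{ij}=\begin{cases}r^{j-i}(I-S_i)S_{j-1},&i<j,\\ \frac12r^{i-j}S_i(I-S_{j-1}),&i\ge j.\end{cases}
\end{equation*}
Each $S_i$ and each $S_iS_j$ is the integral of $C_u$ against a probability measure on $(0,\infty)$. Changing the minus signs to plus signs therefore defines measures $w_{ij}$ with the required domination. Their masses in any column sum to at most $(1+2r)/(1-r)=4+3\sqrt2$. This also shows that $K$ maps into $\X_T^\lambda$ with the stated bound. By the second identity, the partial sums of $KJf$ are the functions $S_Nf$, which tend to $f$ in $L_1(G_T)$.
\end{proof}

\section{The recovery of branches}\label{sec:branches}

Let $\mathbf k=(k_n)_{n\in\N}$ be a sequence of integers with $k_n\ge n$. Consider the tree consisting of one branch, whose $n$th node has label $k_n$. We denote its space, with $\lambda=1$, by $\X_{\mathbf k}$.

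\begin{proposition}\label{prop:branch}
Let $(T_l)_{l\in\N}$ be labelled trees, let $\lambda\in\{0,1\}$, and suppose that
\begin{equation*}
\X_{\mathbf k}\cemb\Bigl(\bigoplus_{l\in\N}\X_{T_l}^\lambda\Bigr)_{\ell_1}.
\end{equation*}
Then some $T_l$ has a branch. If $\lambda=1$, we can choose $T_l$ and the branch so that every node of the branch has an extension in $T_l$ with label in $\{k_n:n\in\N\}$.
\end{proposition}

We keep these hypotheses until the proposition is proved. Put $H=\prod_nH_{k_n}$ and
\begin{equation*}
\Delta=\{(x,y)\in H\times H:y_n\in x_n+\Lambda_{k_n}\text{ for every }n\}.
\end{equation*}
Our first task is to replace the complemented embedding by a Markov chain.

\begin{lemma}\label{lem:chain}
There are a tree $T$ among the $T_l$, a number $u>0$, and random variables $\rX,\rY\in H$, $\rZ,\rZ'\in G_T$ and $\omega$ with the following properties.
\begin{enumerate}
\item[(i)] Each of $\rX,\rY,\rZ,\rZ'$ has Haar distribution.
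\item[(ii)] The family $\omega$ has the law~\eqref{eq:clocks} and is independent of $(\rX,\rZ)$. Given $(\rX,\rZ,\omega)$, the increment $\rZ'-\rZ$ has law $\mu^\omega$.
\item[(iii)] Given $\rZ'$, the variable $\rY$ is independent of $(\rX,\rZ,\omega)$.
\item[(iv)] The event $W=\{(\rX,\rY)\in\Delta\}$ has positive probability.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $R$ be the operator $S_0$ on $L_1(H)$ associated with $\X_{\mathbf k}$. At time $u$, no node of this one-branch tree is erased with probability $e^{-u}$. Independently, the walk at its $n$th node makes more than $k_n^3$ steps with probability less than $1$ and at most $u/n^2$. By Lemma~\ref{lem:groups}(iii), the measures of this semigroup all give positive mass to $\prod_n\Lambda_{k_n}$. Hence $\Gamma_R(\Delta)>0$.

By Proposition~\ref{prop:projection}, $R$ maps $L_1(H)$ boundedly into $\X_{\mathbf k}$. The hypothesis therefore gives a factorisation $R=B\mathbf PA$, where $\mathbf P$ is the direct sum of our projections on $(\bigoplus_l\E_{T_l})_{\ell_1}$. Let
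\begin{equation*}
A_{lj}\colon L_1(H)\to L_1(G_{T_l}),\qquad B_{li}\colon L_1(G_{T_l})\to L_1(H)
\end{equation*}
be the components of $|A|$ and $|B|$, and let $C_u^l$ be the semigroup of $T_l$. From~\eqref{eq:domination} we obtain
\begin{equation*}
\Gamma_R\le\sum_{l,i,j}\int_0^\infty\Gamma_{B_{li}C_u^lA_{lj}}\,dw_{ij}(u)
\end{equation*}
on clopen sets. The right-hand side has total mass at most $(4+3\sqrt2)\norm{A}\norm{B}$, so the inequality also holds on the closed set $\Delta$. After changing notation, we have a tree $T=T_l$, a number $u>0$ and positive operators $A\colon L_1(H)\to L_1(G_T)$ and $B\colon L_1(G_T)\to L_1(H)$ with
\begin{equation}\label{eq:charge}
\Gamma_{BC_uA}(\Delta)>0.
\end{equation}

Replace $A$ by $\ind_{\{A1\le c\}}A$ and $B$ by $\ind_{\{B1\le c\}}B$. The mass removed from $\Gamma_{BC_uA}$ tends to zero as $c\to\infty$, so~\eqref{eq:charge} persists for large $c$. After rescaling, the four functions $A1,A^*1,B1,B^*1$ are at most $1/2$. Now add to $A$ the positive operator
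\begin{equation*}
f\longmapsto\frac{\int f\,(1-A^*1)\,dm}{1-\int A1\,dm}\,(1-A1),
\end{equation*}
and treat $B$ in the same way. Then~\eqref{eq:charge} still holds, and $\Gamma_A$ and $\Gamma_B$ are probability measures with Haar marginals.

Give $(\rX,\rZ)$ the law $\Gamma_A$, and construct $\omega$ and $\rZ'$ as in~(ii). Then $\rZ'$ has Haar distribution. Disintegrating $\Gamma_B$, choose $\rY$ as in~(iii) so that $(\rZ',\rY)$ has law $\Gamma_B$. For bounded Borel $f$ and $g$,
\begin{equation*}
\Ex[f(\rX)g(\rY)]=\Ex[f(\rX)(C_uB^*g)(\rZ)]=\int(BC_uAf)g\,dm.
\end{equation*}
Thus (iv) follows from~\eqref{eq:charge}.
\end{proof}

We next divide the information that $\rZ$ carries about the coordinate $\rX_n$ among the nodes of $T$. Fix $n$ and write $h=h_{k_n}$, so that $h\ge8$. For $x\in H_{k_n}$, let $f_x$ be the density of $\rZ$ given $\rX_n=x$. These densities have average $1$ over $x$, whence $0\le f_x\le e^h$. Choose a finite set $F=\{t_1,\dots,t_N\}\subset T$, depending on $n$, such that
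\begin{equation}\label{eq:approx}
\norm{f_x-E_Ff_x}_1\le e^{-h/2}\qquad(x\in H_{k_n}).
\end{equation}
Define
\begin{equation*}
q_{x,t_j}=\frac{E_{\{t_1,\dots,t_j\}}f_x}{E_{\{t_1,\dots,t_{j-1}\}}f_x},
\end{equation*}
with $0/0=1$, and let $q_{x,t}=1$ for $t\notin F$. The function $q_{x,t}$ is nonnegative and has mean $1$ in the coordinate $t$ when the others are fixed. In particular, $q_{x,t}\le e^{h_{k(t)}}$. For $D\subset T$ put $q_{x,D}=\prod_{t\in D}q_{x,t}$. Then
\begin{equation}\label{eq:chainrule}
q_{x,T}=E_Ff_x,\qquad E_{T\setminus D}\,q_{x,D}=1.
\end{equation}
The second identity follows by integrating out the coordinates of $D\cap F$ in decreasing order of their indices. Set
\begin{equation*}
\eta_n(D)=\log q_{\rX_n,D}(\rZ),\qquad \eta_n(t)=\eta_n(\{t\}).
\end{equation*}
Given $\rX_n=x$, the coordinates of $\rZ$ in $F$ have density $q_{x,T}$. Hence these variables are almost surely finite, and $\eta_n(D)=\sum_{t\in D\cap F}\eta_n(t)$.

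\begin{lemma}\label{lem:moments}
We have $\eta_n(T)\le h$. For every $D\subset T$, the negative part of $\eta_n(D)$ satisfies $\Ex\,\eta_n(D)^-\le1$ and $\norm{\eta_n(D)^-}_2\le\sqrt2$, and $\norm{\eta_n(D)}_2\le2h$. Moreover,
\begin{equation}\label{eq:variance}
\sum_{k(t)<k_n}\Ex\,\eta_n(t)^2\le3\cdot8^{-k_n}h^2.
\end{equation}
\end{lemma}
\begin{proof}
The first claim follows from $f_x\le e^h$. By~\eqref{eq:chainrule},
\begin{equation*}
\Ex\bigl[e^{-\eta_n(D)}\bigm|\rX_n=x\bigr]\le\int q_{x,T\setminus D}\,dm=1.
\end{equation*}
Thus $\Prob(\eta_n(D)<-y)\le e^{-y}$ for $y>0$, which gives both bounds on the negative part. The bound on $\norm{\eta_n(D)}_2$ follows from $|\eta_n(D)|\le h+\eta_n(D)^-+\eta_n(T\setminus D)^-$.

For real $y$ we have $y^2\le(2+y^+)(e^{-y}-1+y)$. For $y\le0$ this is Taylor's inequality, and for $y\ge0$ it reduces to $(2+y)e^{-y}\ge2-y$. Put $y=\log q_{x,t}$, multiply by $q_{x,t}$, and integrate in the coordinate $t$. Averaging over the conditional law of the earlier coordinates and over $x$ gives
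\begin{equation*}
\Ex\,\eta_n(t)^2\le(2+h_{k(t)})\,\Ex\,\eta_n(t).
\end{equation*}
The numbers $\Ex\,\eta_n(t)$ are therefore nonnegative, and their sum is at most $h$. So the left-hand side of~\eqref{eq:variance} is at most $3h_{k_n-1}h$, and Lemma~\ref{lem:groups}(i) applies.
\end{proof}

Call a node $t$ \emph{$n$-lost} if it is erased, or if $k(t)>k_n$ and $N_t\ge1$. The second clause reflects the fact that one step on a much larger expander is as destructive for $\rX_n$ as an erasure. The following estimate says that, on $W$, the lost nodes carry a negligible share of the information.

\begin{lemma}\label{lem:loss}
Let $D$ be a set of $n$-lost nodes depending measurably on $\omega$. Then
\begin{equation*}
\Ex[\ind_W\,\eta_n(D)]\le5\sqrt h,\qquad 0\le\Ex[\ind_W(h-\eta_n(T))]\le5\sqrt h.
\end{equation*}
\end{lemma}
\begin{proof}
We first show that the event $W'=W\cap\{\eta_n(T\setminus D)\le h-2\sqrt h\}$ satisfies
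\begin{equation}\label{eq:bad}
\Prob(W')\le3e^{-\sqrt h}.
\end{equation}
Condition on $\omega$. This fixes $D$ and does not change the law of $(\rX,\rZ)$. For $x\in H_{k_n}$, let
\begin{equation*}
\beta_x(z)=\Prob(\rY_n\in x+\Lambda_{k_n}\mid\rZ'=z),\qquad b_x=\beta_x*\mu^\omega.
\end{equation*}
Then $0\le b_x\le1$. Since $\rZ'$ and $\rY$ have Haar distribution, $\int b_x\,dm=|\Lambda_{k_n}|e^{-h}\le e^{\sqrt h-h}$. If a character is nontrivial at some node of $D$, the corresponding Fourier coefficient of $\mu^\omega$ has modulus at most $e^{-h}$. Indeed, it vanishes if that node is erased, and otherwise Lemma~\ref{lem:groups}(ii) applies. Parseval's identity gives
\begin{equation}\label{eq:parseval}
\norm{b_x-E_{T\setminus D}b_x}_2\le e^{-h}.
\end{equation}

Put $\Sigma_x=\{q_{x,T\setminus D}\le e^{h-2\sqrt h}\}$. By parts (ii) and (iii) of Lemma~\ref{lem:chain}, we have $\Prob(W\mid\rX,\rZ,\omega)\le b_{\rX_n}(\rZ)$. Hence $\Prob(W'\mid\omega)$ is at most the average over $x$ of $\int_{\Sigma_x}f_xb_x\,dm$. Using~\eqref{eq:approx}, \eqref{eq:parseval} and $\norm{q_{x,T}}_2\le e^{h/2}$, and then~\eqref{eq:chainrule}, we find
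\begin{align*}
\int_{\Sigma_x}f_xb_x\,dm
&\le2e^{-h/2}+\int_{\Sigma_x}q_{x,T}\,E_{T\setminus D}b_x\,dm\\
&\le2e^{-h/2}+e^{h-2\sqrt h}\int q_{x,D}\,E_{T\setminus D}b_x\,dm\\
&=2e^{-h/2}+e^{h-2\sqrt h}\int b_x\,dm\le3e^{-\sqrt h}.
\end{align*}
This proves~\eqref{eq:bad}.

On $W\setminus W'$ we have $\eta_n(D)=\eta_n(T)-\eta_n(T\setminus D)\le2\sqrt h$. The bound $\norm{\eta_n(D)}_2\le2h$ remains valid for the random set $D$, because $\omega$ is independent of $(\rX,\rZ)$. By the Cauchy--Schwarz inequality, the contribution of $W'$ is at most $2\sqrt3\,he^{-\sqrt h/2}\le3\sqrt h$. This proves the first estimate. For the second, take $D=\emptyset$ in~\eqref{eq:bad}. The nonnegative variable $h-\eta_n(T)$ is then at most $2\sqrt h$ on $W\setminus W'$ and has $L_2$-norm at most $2h$, so the same argument applies.
\end{proof}

We now let $n$ vary. Define a finitely supported signed measure $\theta_n$ on $T$ by
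\begin{equation*}
\theta_n(D)=h_{k_n}^{-1}\,\Ex[\ind_W\,\eta_n(D)]\qquad(D\subset T).
\end{equation*}
Lemmas~\ref{lem:moments} and~\ref{lem:loss}, together with $\eta_n(t)\le h_{k(t)}$, give
\begin{equation}\label{eq:theta}
-h_{k_n}^{-1}\le\theta_n(D)\le2,\qquad \theta_n(T)\to\Prob(W)>0,\qquad \theta_n(\{t\})\to0\quad(t\in T).
\end{equation}
The next lemma describes two kinds of sets on which these measures cannot concentrate. For the first kind it is essential that $W$ does not depend on $n$.

\begin{lemma}\label{lem:escape}
For each $n$, let $O_n\subset T$, and let $(U_{n,t})_{t\in O_n}$ be pairwise disjoint subsets of $T$ with union $U_n$. For $t\in O_n$, let $\zeta_{n,t}$ be a $\{0,1\}$-valued function of $(M_t,N_t)$ with mean at least $p_n>0$. Assume that all nodes of $U_{n,t}$ are $n$-lost whenever $\zeta_{n,t}=1$. Then $\theta_n(U_n)\to0$ in each of the following cases.
\begin{enumerate}
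\item[(a)] We have $\inf_np_n>0$, and each node belongs to only finitely many $O_n$.
\item[(b)] We have $\inf_n2^{k_n}p_n>0$, and every $t\in O_n$ satisfies $U_{n,t}=\{t\}$ and $k(t)<k_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $D_n$ be the union of those $U_{n,t}$ for which $\zeta_{n,t}=1$, and put
\begin{equation*}
\Xi_n=h_{k_n}^{-1}\sum_{t\in O_n}(\zeta_{n,t}-\Ex\zeta_{n,t})\,\eta_n(U_{n,t}).
\end{equation*}
Only finitely many terms are nonzero. The variable $\Xi_n$ is the difference between $\eta_n(D_n)/h_{k_n}$ and its conditional expectation given $(\rX,\rZ)$, so $\norm{\Xi_n}_2\le2$. The negative part of $\theta_n$ has mass at most $h_{k_n}^{-1}$. Therefore Lemma~\ref{lem:loss} yields
\begin{equation}\label{eq:escape}
p_n\theta_n(U_n)\le h_{k_n}^{-1}+\sum_{t\in O_n}(\Ex\zeta_{n,t})\,\theta_n(U_{n,t})\le6h_{k_n}^{-1/2}-\Ex[\ind_W\Xi_n].
\end{equation}

In case~(a), fix a finite set $F_0\subset T$. For large $n$ it is disjoint from $O_n$, and then $\Xi_n$ has conditional mean zero given $\rX$, $\rZ$ and $(M_t,N_t)_{t\in F_0}$. Since $(\Xi_n)$ is bounded in $L_2$ and consists of functions of $(\rX,\rZ,\omega)$, it is weakly null. Hence the right-hand side of~\eqref{eq:escape} tends to zero.

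In case~(b), independence and~\eqref{eq:variance} give $\norm{\Xi_n}_2^2\le3\cdot8^{-k_n}$. The right-hand side of~\eqref{eq:escape} is thus $O(8^{-k_n/2})$, which is $o(p_n)$. In both cases $\limsup_n\theta_n(U_n)\le0$, and the lower bound in~\eqref{eq:theta} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:branch}]
For $s\in T$ write $T[s]=\{t\in T:s\sqsubseteq t\}$. Put $T[\emptyset]=T$, and regard the nodes of length one as the immediate successors of $\emptyset$. Choose an infinite set $\mathbb M\subset\N$ such that
\begin{equation*}
\theta(s)=\lim_{n\in\mathbb M}\theta_n(T[s])
\end{equation*}
exists for every $s\in T\cup\{\emptyset\}$. By~\eqref{eq:theta}, these limits are nonnegative and $\theta(\emptyset)>0$.

We claim that if $\theta(t)=0$ for all immediate successors $t$ of $s$, then $\theta(s)=0$. Choose finite sets $F_n$ which increase to the set of these successors so slowly that $\sum_{t\in F_n}\theta_n(T[t])\to0$ along $\mathbb M$. Let $O_n$ consist of the immediate successors outside $F_n$. Apply Lemma~\ref{lem:escape}(a) with
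\begin{equation*}
U_{n,t}=T[t],\qquad \zeta_{n,t}=\ind_{\{M_t\ge1\}},\qquad p_n=1-\exp(-u2^{-|s|-1}).
\end{equation*}
We obtain $\sum_{t\in O_n}\theta_n(T[t])\to0$. Since single nodes are negligible by~\eqref{eq:theta}, the claim follows. Starting from $\emptyset$, we can therefore select a branch all of whose nodes $s$ satisfy $\theta(s)>0$.

Now suppose that $\lambda=1$. We use Lemma~\ref{lem:escape} twice more, with $U_{n,t}=\{t\}$. Case~(a) applies to
\begin{equation*}
O_n=\{t:k(t)>k_n\},\qquad \zeta_{n,t}=\ind_{\{N_t\ge1\}},\qquad p_n=1-e^{-u}.
\end{equation*}
Because $|t|\le k(t)$, case~(b) applies to
\begin{equation*}
O_n=\{t:k(t)<k_n\},\qquad \zeta_{n,t}=\ind_{\{M_t\ge1\}},\qquad p_n=1-\exp(-u2^{-k_n}).
\end{equation*}
Hence $\theta_n(\{t:k(t)\ne k_n\})\to0$. If no node of $T[s]$ has its label in $\{k_n:n\in\N\}$, then
\begin{equation*}
\theta_n(T[s])\le\theta_n(\{t:k(t)\ne k_n\})+h_{k_n}^{-1}\longrightarrow0,
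\end{equation*}
so $s$ does not lie on the selected branch.
\end{proof}

\begin{corollary}\label{cor:L1}
If $\ell_1(\X_T^\lambda)$ contains a copy of $L_1[0,1]$, then $T$ satisfies the conclusion of Proposition~\ref{prop:branch} for every sequence $\mathbf k$ with $k_n\ge n$.
\end{corollary}
\begin{proof}
As a real space, the complex version of $\ell_1(\X_T^\lambda)$ is isomorphic to its real version. We may therefore work over $\mathbb R$. By Proposition~\ref{prop:projection} and the Enflo--Starbird theorem quoted in the introduction, $\ell_1(\X_T^\lambda)\cong L_1[0,1]$. Since $\X_{\mathbf k}\cemb L_1[0,1]$, Proposition~\ref{prop:branch} applies.
\end{proof}

\section{The universal example}\label{sec:universal}

Fix an injection $\gamma$ from the nonempty binary words into the even positive integers, with $\gamma(v)\ge|v|$. Let $\mathbb T$ be the tree of all pairs $(v,s)\in2^n\times\N_0^n$, $n\in\N$, and give $(v,s)$ the label $\gamma(v)$. We set
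\begin{equation*}
\mathcal U=\ell_1(\X_{\mathbb T}).
\end{equation*}
Proposition~\ref{prop:projection} identifies $\mathcal U$ isometrically with the range of a projection $\mathbf P$ on $L_1[0,1]$ of norm at most $4+3\sqrt2$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
No node of $\mathbb T$ has an odd label. Corollary~\ref{cor:L1}, with $k_n=2n-1$, shows that $\mathcal U$ contains no copy of $L_1[0,1]$.

Let $\preccurlyeq$ be an analytic quasi-order, and take $\mathcal S$ from Theorem~\ref{thm:normal}. For $a\in2^\N$, consider the subtree
\begin{equation*}
T_a=\{(v,s)\in\mathbb T:(v,a|n,s)\in\mathcal S,\text{ where }n=|v|\}.
\end{equation*}
Let $\Pi_a$ act as $E_{T_a}$ on each summand of $\mathcal U$. The map $a\mapsto T_a$ is continuous. By Lemma~\ref{lem:subtree}, the $\Pi_a$ form a strongly continuous family of contractive projections, and $\mathcal U_a$ is isometric to $\ell_1(\X_{T_a})$.

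Suppose that $a\preccurlyeq b$, and choose $\alpha$ as in Theorem~\ref{thm:normal}(i). By part~(iii) of that theorem, the map
\begin{equation*}
(v,s)\longmapsto(v,s+\alpha|n)\qquad(n=|v|)
\end{equation*}
takes $T_a$ into $T_b$. It is a tree isomorphism onto a subtree of $T_b$, and it preserves lengths and labels. Lemma~\ref{lem:subtree} gives $\mathcal U_a\cemb\mathcal U_b$.

Conversely, suppose that $\mathcal U_a\cemb\mathcal U_b$, and put $k_n=\gamma(a|n)$. By Theorem~\ref{thm:normal}(ii), the nodes $(a|n,(0,\dots,0))$ form a branch of $T_a$. Thus $\X_{\mathbf k}\cemb\mathcal U_a\cemb\ell_1(\X_{T_b})$. Proposition~\ref{prop:branch} provides a branch $(c|n,\alpha|n)_{n\in\N}$ of $T_b$, each node of which has an extension $(v,s)$ with $\gamma(v)\in\{\gamma(a|j):j\in\N\}$. As $\gamma$ is injective, every such $v$ is an initial segment of $a$. Hence $c=a$, and $(a|n,b|n,\alpha|n)\in\mathcal S$ for all $n$. This means that $a\preccurlyeq b$.

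We have proved the first equivalence in~\eqref{eq:main}, and the second follows from~\eqref{eq:decomposition}. Finally, $a\mapsto\Pi_a\mathbf P$ is a strongly continuous map into the projections on $L_1[0,1]$. It reduces $\preccurlyeq$ to complemented embeddability, and also to isomorphism when $\preccurlyeq$ is an equivalence relation. Both relations are analytic, so both are complete.
\end{proof}

\section{The Schur examples}\label{sec:schur}

Let $\mathbb D$ be the tree of all nonempty binary words, labelled by $\gamma$. Each label now occurs at most once, and this gives the compactness used in~\cite[Section~4]{Acuaviva}.

\begin{lemma}\label{lem:schur}
The space $\X_{\mathbb D}$ has the Schur property.
\end{lemma}
\begin{proof}
By~\eqref{eq:symbol} and Lemma~\ref{lem:groups}(ii), we have $\psi(\chi)\ge\gamma(v)/2$ whenever $\chi_v$ is nontrivial. So $\psi$ has finite sublevel sets, and each $S_n$ is compact on $L_2(G_{\mathbb D})$. By truncation, $S_n$ maps uniformly integrable sets to relatively compact subsets of $L_1(G_{\mathbb D})$.

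Let $(f_j)$ be a weakly null sequence in the unit ball of $\X_{\mathbb D}$. It is weakly null in $L_1(G_{\mathbb D})$, hence uniformly integrable, and so $\norm{S_nf_j}_1\to0$ for each $n\in\N$. Since $\norm{f_j}_1\le\norm{S_nf_j}_1+2^{-n/2}$, we get $\norm{f_j}_1\to0$. Every coordinate of $Jf_j$ therefore tends to zero in norm. When $\E_{\mathbb D}$ is viewed as $L_1$ of a probability space, the sequence $(Jf_j)$ tends to zero both weakly and in measure. It follows that it tends to zero in norm.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:schur}]
Put $\mathcal V=\ell_1(\ell_1(\X_{\mathbb D}))$. This is an $\ell_1$-sum of Schur spaces, so it has the Schur property. Proposition~\ref{prop:projection} identifies it with a complemented subspace of $L_1[0,1]$.

Write $\preccurlyeq$ as a union of compact relations $R_j$, $j\in\N$, each containing the diagonal. A composition of compact relations is compact, so by transitivity we may arrange that $R_j\circ R_j\subset R_{j+1}$. Then $R_i\circ R_j\subset R_{i+j}$ for all $i,j\in\N$. Let $T_{a,j}\subset\mathbb D$ consist of the nonempty initial segments of members of the compact set $\{c:cR_ja\}$. The branches of $T_{a,j}$ correspond exactly to the members of this set. By Lemma~\ref{lem:subtree},
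\begin{equation*}
\mathcal V_a=\ell_1\Bigl(\Bigl(\bigoplus_{j\in\N}\X_{T_{a,j}}\Bigr)_{\ell_1}\Bigr)
\end{equation*}
is the range of a contractive projection on $\mathcal V$. This projection is a Borel function of $a$, because each set $\{a:v\in T_{a,j}\}$ is compact.

If $aR_ib$, then $T_{a,j}\subset T_{b,i+j}$ for all $j$, and so $\mathcal V_a\cemb\mathcal V_b$. Conversely, suppose that $\mathcal V_a\cemb\mathcal V_b$. Since $a$ determines a branch of $T_{a,1}$, we can apply Proposition~\ref{prop:branch} with $k_n=\gamma(a|n)$. As in Section~\ref{sec:universal}, it shows that $a$ determines a branch of some $T_{b,j}$. Hence $aR_jb$. Together with~\eqref{eq:decomposition}, this proves~\eqref{eq:main} for the spaces $\mathcal V_a$.

For the last assertion, take for $\preccurlyeq$ the relation of eventual equality on the Cantor set $(2^\N)^\N$. This relation is $\sigma$-compact, and Kechris and Louveau~\cite{KL} proved that it is not Borel reducible to the orbit relation of any Borel action of a Polish group.
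\end{proof}

\section{The well-founded examples}\label{sec:wf}

We finally take $\lambda=0$. Let $\mathbb S$ be the tree of all nonempty finite sequences of positive integers, with labels $k(t)=|t|$. For a subtree $T\subset\mathbb S$, put $\mathcal W_T=\ell_1(\X_T^0)$. By Lemma~\ref{lem:subtree}, this is the range of a contractive projection $\Pi_T$ on $\mathcal W_{\mathbb S}$, and $T\mapsto\Pi_T$ is strongly continuous. In particular, each $\mathcal W_T$ is a complemented subspace of $L_1[0,1]$.

\begin{proposition}\label{prop:wf}
If $T$ has a branch, then $\mathcal W_T\cong L_1[0,1]$. If $T$ is well founded, then $\mathcal W_T$ contains no copy of $L_1[0,1]$.
\end{proposition}
\begin{proof}
Let $T'$ be a branch of $T$. For the semigroup of $T'$, the measure $\mu^\omega$ equals $\delta_0$ with probability $e^{-u}$. Thus $\norm{I-C_u}\le2u$ and $\norm{I-S_n}\le2^{1-n}$, so $\X_{T'}^0$ is $L_1(G_{T'})$ with an equivalent norm. Hence $L_1[0,1]\cemb\mathcal W_T$, and~\eqref{eq:decomposition} gives the first assertion. The second follows from Corollary~\ref{cor:L1}.
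\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:brs}]
Let $Z$ be a separable Banach space as in the statement, and let $\mathcal A$ be the set of subtrees $T\subset\mathbb S$ for which $\mathcal W_T$ embeds in $Z$. Fix a dense sequence $(f_j)$ in $\mathcal W_{\mathbb S}$. Then $T\in\mathcal A$ if and only if there are $C\in\N$ and $(z_j)\in Z^\N$ such that
\begin{equation*}
C^{-1}\Bigl\lVert\sum_jc_j\Pi_Tf_j\Bigr\rVert\le\Bigl\lVert\sum_jc_jz_j\Bigr\rVert\le C\Bigl\lVert\sum_jc_j\Pi_Tf_j\Bigr\rVert
\end{equation*}
for all finitely supported scalar sequences $(c_j)$. This condition on $(T,C,(z_j))$ is closed, so $\mathcal A$ is analytic. By Proposition~\ref{prop:wf}, it contains every well-founded tree. The well-founded trees do not form an analytic set~\cite[Section~27.A]{Kechris}, so some $T\in\mathcal A$ has a branch. For this tree, $\mathcal W_T\cong L_1[0,1]$ embeds in $Z$.
\end{proof}

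\end{document}
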